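\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\mF}{{\mathbb F}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\bH}{{\bf H}}
\newcommand{\sA}{{\sf A}}
\newcommand{\sJ}{{\sf J}}
\newcommand{\sT}{{\sf T}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cE}{{\mathscr E}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cL}{{\mathscr L}}
\newcommand{\cX}{{\mathscr X}}
\newcommand{\co}{{\mathscr O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\oV}{{\overline V}}
\newcommand{\tZ}{{\widetilde Z}}
\newcommand{\Spec}{{\rm Spec}}
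\newcommand{\GL}{{\rm GL}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Frac}{{\rm Frac}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\pr}{{\rm pr}}

\begin{document}

\title{Clean models and infinitesimal stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
Let $\cF$ be a locally constant constructible sheaf of $\ell$-torsion on a smooth open subset of a projective variety $X$, over an algebraically closed field of characteristic $p\neq\ell$. We prove that $\cF$ becomes {\em clean}, in the sense of Kato and Abbes--Saito, on a smooth proper algebraic stack birational to $X$ whose stabilizers have no point of order $p$. Such stabilizers absorb no wild monodromy. The dimension, the rank and the characteristic are arbitrary. The main step is to dominate any Galois torsor by a finite group action on a smooth projective variety for which all the logarithmic fixed schemes are divisors. These divisors give the conductors on the clean model. They also give a Riemann--Roch formula for $\cF$ on a dense open subset, in which only ramification numbers of codimension one points appear.

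\section{Introduction}

\subsection{}
We show in this article that the wild ramification of an \'etale sheaf can always be brought to a normal form by a birational transformation, if infinitesimal and tame stabilizers are allowed on the model.

\subsection{}\label{intro2}
Let $k$ be an algebraically closed field of characteristic $p>0$, $X$ a smooth $k$-variety, $D$ a divisor with simple normal crossings and $\cF$ a locally constant constructible sheaf on $U=X-D$. Extending a definition of Kato in rank one, Abbes and Saito \cite{AS} call $\cF$ {\em clean} along $D$ if it is, \'etale locally on $X$, a direct sum of sheaves of the following kind. Each has a single slope along every component of $D$, its ramification is bounded by the divisor formed by these slopes, and its refined Swan conductors vanish nowhere. They raise the expectation (\cite{AS} 1.14) that every sheaf becomes clean on some smooth modification of $X$ which does not change $U$.

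Kato proved this for sheaves of rank one on surfaces (\cite{Ka} 4.1). The analogue for flat meromorphic connections in characteristic zero is the resolution of turning points of Kedlaya \cite{Ke} and Mochizuki \cite{Mo}. In characteristic $p$, the singular support and the characteristic cycle of an arbitrary sheaf have since been constructed by Beilinson \cite{Be} and Saito \cite{Sa2}; see \cite{SXY} for a microlocal approach. These constructions avoid the existence problem and give no normal form.

\subsection{}
Already in rank one, the expectation implies that every variety has a smooth proper birational model (\ref{necessity}). It is therefore natural to look for the model among algebraic stacks. Some restriction is needed. Up to an inseparable extension, de Jong's theorem \cite{dJ2} gives a smooth Deligne--Mumford model on which $\cF$ is not ramified at all, because its ramification has been moved into the stabilizers. Wild monodromy can be hidden in this way only by points of order $p$ of the stabilizers. We prove that a clean model exists when such points are forbidden.

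\begin{teo}\label{main}
Let $X$ be a projective variety over $k$, $U$ a smooth dense open subscheme and $V$ a connected Galois torsor over $U$. There exist a product $\bH$ of general linear groups acting on an snc-pair $(Z,D_Z)$, a normal projective variety $X'$ and birational morphisms
\[
\cX=[Z/\bH]\longrightarrow X'\longrightarrow X
\]
sending $Z-D_Z$ into $U$, with the following properties.
\begin{itemize}
\item[{\rm (i)}] The stack $\cX$ is smooth and proper, and $\cX\to X'$ is bijective on points. Each stabilizer is an extension of an abelian group of order prime to $p$ by an infinitesimal group scheme.
\item[{\rm (ii)}] The inertia group of $V$ at any point of $Z$ is the unique $p$-Sylow subgroup of its inertia group at the image point of $X'$.
\item[{\rm (iii)}] The pull-back of every locally constant constructible sheaf of $\Lambda$-modules on $U$ trivialized by $V$ is clean along $D_Z$.
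\end{itemize}
\end{teo}

\subsection{}
The theorem does not settle the expectation of \cite{AS} as it is stated there. Our model is a stack, and $\cX\to X$ is an isomorphism only over a dense open subset of $U$. The stabilizers may be non-trivial along divisors, so the conductors on $\cX$ need not be those on $X'$.

\subsection{}
The first half of the proof is a statement on varieties. Let a finite group $G$ act on an snc-pair $(Y,E)$, freely on $Y-E$. The {\em logarithmic fixed scheme} of $\sigma\in G$ is defined, near a fixed point, by the equations $\sigma^*m/m=1$, where $m$ runs over the functions invertible outside $E$. On a curve it is the divisor whose multiplicities are the lower ramification breaks of $\sigma$. In higher dimension it need not be a divisor. We call the action {\em good} if it is a divisor $D_\sigma$ for each $\sigma\neq 1$ and if two combinatorial conditions hold (\ref{gooddef}).

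\begin{teo}\label{good}
Let $X,U,V$ be as in {\rm \ref{main}}. There exist a good action of a finite group $G$ on a connected projective snc-pair $(Y,E)$, a $G$-invariant morphism $Y\to X$ and a dense open subscheme $U'$ of $U$, such that $W=Y-E$ is mapped onto $U'$, that $W/G\to U'$ is a finite universal homeomorphism and that $W\to U$ factors through $V$.
\end{teo}

With the logarithmic trace formula of Kato and Saito \cite{KS}, this gives an extension of the Grothendieck--Ogg--Shafarevich formula. Its only ramification data are the multiplicities of the $D_\sigma$ at the generic points of $E$.

\begin{teo}\label{RR}
In the situation of {\rm \ref{good}}, assume that $\Lambda$ is a field. Let $\cF$ be a locally constant constructible sheaf of $\Lambda$-modules on $U$ trivialized by $V$, and let $\beta$ be the Brauer character of the corresponding representation of $G$. Then
\[
\chi_c(U',\cF)=\frac1{|G|}\int_Y c\big(T_Y(-\log E)\big)\Big(\rk(\cF)+\sum_{\sigma}\beta(\sigma)\frac{D_\sigma}{1+D_\sigma}\Big),
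\]
where $\sigma$ runs over the non-trivial elements of $G$ of $p$-power order.
\end{teo}

By noetherian induction, the Euler characteristic of any constructible sheaf is a finite sum of such terms.

\subsection{}
To prove \ref{good}, we refine de Jong's towers of nodal curves so that the fixed loci are unions of strata at each level. We then twist each level by a power of Frobenius much larger than the one used at the next level. This makes the fixed ideals monomial after a logarithmic blow-up. Inseparable extensions of the base of a fibration in curves were used earlier by Deligne and Laumon \cite{Lau} and by Temkin \cite{Te2}.

To prove \ref{main}, we use the $D_\sigma$ to define a lattice in the group algebra of $G$, which is a vector bundle on $Y$. The quotient of its frame bundle by $G$ turns out to be smooth, and its ramification is computed by a Lang equation. The lattice is modelled on the Hopf orders attached by Larson \cite{La} to group valuations. The idea of letting a wild group degenerate to an infinitesimal one is familiar over a discrete valuation ring; see \cite{Ro}. The case of a cyclic group in \ref{quot} is close to \cite{KL}. For the use of the divisors $D_\sigma$ on surfaces, see \cite{KSS} and \cite{Ka}.

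\subsection{}
Section \ref{not} contains the notation and a criterion for cleanliness. The towers are constructed in \S\ref{towers}. Theorems \ref{good} and \ref{RR} are proved in \S\ref{goodsec}. In \S\ref{insep} we remove the inseparable extension of the function field. Section \ref{lattice} studies the lattice, and \S\ref{end} completes the proof of \ref{main}.

\section{Notation and preliminaries}\label{not}

\subsection{}
We fix an algebraically closed field $k$ of characteristic $p>0$, a finite local ring $\Lambda$ of residue characteristic $\ell\neq p$ and a non-trivial character $\psi\colon\mF_p\to\Lambda^\times$. A {\em variety} is an integral separated $k$-scheme of finite type. Points are closed unless they are called generic. An {\em snc-pair} is a smooth $k$-scheme with a simple normal crossing divisor. A {\em toroidal pair} $(Y,E)$ is a normal variety with a divisor whose associated logarithmic structure is fine, saturated and log-smooth over $k$. A {\em boundary divisor} is a Cartier divisor supported in $E$.

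A {\em monomial} at a point $y$ is an element of $\widehat\co_{Y,y}$ which is invertible outside $E$; units are monomials. Monomials $T_1,\dots,T_d$ are {\em log coordinates} if the $d\log T_i$ form a basis of $\Omega^1_Y(\log E)$ at $y$. The ideal of a reduced closed union of strata is generated by monomials.

\subsection{}\label{Isigma}
Let $\sigma$ be an automorphism of a toroidal pair which fixes a point $y$ and multiplies every monomial at $y$ by a unit. We denote by $I_\sigma\subset\widehat\co_{Y,y}$ the ideal generated by the elements $\sigma^*m/m-1$, for all monomials $m$. It contains $\sigma^*f-f$ for every $f$, since $f$ or $1+f$ is a unit.

\begin{lem}\label{coords}
In {\rm \ref{Isigma}}, assume that $\sigma$ has $p$-power order. Then $I_\sigma$ is contained in the ideal $\fa$ of the reduced fixed locus of $\sigma$. If $T_1,\dots,T_d$ are log coordinates, $I_\sigma$ is generated by the $\sigma^*T_i/T_i-1$.
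\end{lem}

The unit $u=\sigma^*m/m$ has norm $1$, and $\sigma$ acts trivially modulo $\fa$. So $u$ is a $p$-power root of unity in a reduced ring of characteristic $p$ modulo $\fa$, and $u\equiv1$. Let $\fm$ be the maximal ideal. The maps $f\mapsto\sigma^*f-f$ and $m\mapsto\sigma^*m/m-1$ form a logarithmic derivation with values in $I_\sigma/\fm I_\sigma$. They induce a surjection from $\Omega^1_Y(\log E)\otimes k(y)$ onto this space, and we conclude by Nakayama's lemma.

\subsection{}\label{dil}
Let $(X,D)$ be an snc-pair, $U=X-D$ and $R$ an effective boundary divisor. We write $X^{(R)}$ for the dilatation $(X*_kX)^{(R)}$ of (\cite{AS} 5.31). It contains $U\times U$ and is smooth over $X$ through $\pr_2$. Its fiber $\Theta_x$ at a point $x$ of $R$ is the vector space dual to $\Omega^1_X(\log D)(R)\otimes k(x)$.

The two pull-backs to $X^{(R)}$ of a boundary divisor $F$ coincide, and the ideal of the framed diagonal is mapped into $\co(-R)$. Hence, for a section $f$ of $\co_X(F)$, we have
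\begin{equation}\label{dila}
\pr_1^*f-\pr_2^*f\in\co(F-R).
\end{equation}
The restriction of this section to $\Theta_x$ is the linear map defined by $df\in\Omega^1_X(\log D)(F)$. For cleanliness we refer to (\cite{AS} 8.23 and 8.25). It suffices to check it at closed points.

\begin{lem}\label{crit}
Let $V$ be a torsor over $U$ under a $p$-group $Q$, $\oV$ the normalization of $X$ in $V$, $Q_0$ a central subgroup of $Q$ and $x\in R$. Assume that the $Q$-torsor $V\times V\to U\times V$ extends to a $Q$-torsor over $X^{(R)}\times_X\oV$, and that its restriction to the fiber $\Theta_x$ at a point of $\oV$ above $x$ has monodromy group $Q_0$. Let $M\neq0$ be a finite $\Lambda[Q]$-module with $M^{Q_0}=0$. Then, in a neighborhood of $x$, the sheaf $\cF$ associated to $M$ is isoclinic of conductor $R$ and clean.
\end{lem}

By (\cite{AS} 7.17), the ramification of $V/U$ is bounded by $R+$ at the generic points of $D$. As $Q$ is a $p$-group, it is bounded by $R+$ along $D$ (\cite{AS} 7.19), and so is that of $\cF$ (\cite{AS} 8.2).

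Let $S$ be the Fourier dual support of the $R$-specialization of ${\mathscr H}\!om(\pr_2^*\cF,\pr_1^*\cF)$. By (\cite{AS} 8.19), $S$ is closed and finite over $R$, and its pull-back to $\oV$ is the Fourier dual support of the specialization of $\cF\boxtimes\Lambda_V$. This last specialization is additive, and it is associated to $M$ and to the extended torsor. Its restriction to $\Theta_x$ is a sum of sheaves $N\otimes\cL_\psi(l)$ with $l$ linear (\cite{AS} 3.7). No $l$ is zero, because $M^{Q_0}=0$. After shrinking $X$ around $x$, the set $S$ therefore misses the zero section.

It remains to compute the slopes at a generic point $\xi$ of $D$. They are at most the multiplicity $r$ of $R$ at $\xi$ (\cite{AS} 8.8). Suppose that $r>0$ and that $\cF$ has a non-zero summand of slope $<r$ on an \'etale neighborhood of $\xi$. A covering whose logarithmic ramification is bounded by $r$ is split on the geometric fiber of $X^{(R)}$ at $\xi$ (\cite{Sa1} 1.13). So this summand specializes to a constant sheaf, and $S$ contains the origin above $\xi$. This is a contradiction.

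\subsection{}\label{lang}
We now describe torsors to which \ref{crit} applies. Let $\sA$ be a finite associative $\mF_p$-algebra with a basis $b_0=1,b_1,\dots,b_n$. Let $F_0=0,F_1,\dots,F_n$ be effective boundary divisors on $X$, called {\em weights}. We assume that they are totally ordered, that $F_1,\dots,F_n$ pass through $x$, and that $b_\alpha b_\beta$ is a combination of elements $b_\gamma$ with $F_\gamma\geq F_\alpha+F_\beta$. Let $F$ be the largest weight, $\sJ$ the span of $b_1,\dots,b_n$ and $\sT$ the span of the $b_\alpha$ of weight $F$. Then $\sJ$ is a nilpotent ideal and $\sJ\sT=\sT\sJ=0$.

Let $Q$ be a subgroup of $1+\sJ$, $Q_0=Q\cap(1+\sT)$ and $V$ a $Q$-torsor over $U$. Suppose given
\begin{equation}\label{langa}
h=1+\sum_{\alpha\geq1}h_\alpha b_\alpha,\qquad h_\alpha\in\Gamma(\oV,\co(F_\alpha)),\qquad \sigma^*h=\sigma h\quad(\sigma\in Q).
\end{equation}
We denote by $\varphi$ the ring endomorphism which raises the coefficients of the $b_\alpha$ to the $p$-th power, and put
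\[
R=pF,\qquad \cA'=\bigoplus_\alpha\co(pF_\alpha)\,b_\alpha,\qquad g=h^{-1}\varphi(h).
\]
Then $\cA'$ is a sheaf of rings. The element $g$ is $Q$-invariant, so it is a unit of $\cA'$ defined on $X$. We have
\begin{equation}\label{langb}
dg\cdot g^{-1}=-h^{-1}dh\ \in\ \cA'\otimes\Omega^1_X(\log D).
\end{equation}
Let $\omega\in\sT\otimes\Omega_X^1(\log D)(R)$ be the part of weight $F$ of this form.

\begin{prop}\label{langcrit}
In {\rm \ref{lang}}, assume that the section $\lambda(\omega)$ of $\Omega_X^1(\log D)(R)$ does not vanish at $x$, for every linear form $\lambda\colon\sT\to\mF_p$ which is not zero on $Q_0-1$. Then the assumptions of {\rm \ref{crit}} on $V$ are satisfied.
\end{prop}

We indicate pull-backs from the two factors by indices $1$ and $2$, and put $c=h_2g_1g_2^{-1}h_2^{-1}$. By \eqref{dila}, we have on $X^{(R)}\times_X\oV$
\[
c-1=h_2(g_1-g_2)g_2^{-1}h_2^{-1}\in\cA'(-R).
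\]
Since $pF_\alpha\leq R$, the element $c$ is a regular section of $1+\sJ\otimes\co$. The Lang equation $u^{-1}\varphi(u)=c$, with $u\in1+\sJ\otimes\co$, thus defines an \'etale torsor under the finite group $1+\sJ$ over the normal scheme $X^{(R)}\times_X\oV$. On $V\times V$ it has the solution $u=h_1h_2^{-1}$, which is equivariant for the action of $Q$ on the first factor. So $V\times V$ is an open and closed part of the Lang torsor over $U\times V$. Its closure is the required $Q$-torsor.

As $F_\alpha$ passes through $x$ for $\alpha\geq1$, the image of $h$ in the fiber of $\cA'$ at a point above $x$ is $1$. Moreover, the map $\co(pF_\alpha-R)\to\co$ vanishes at $x$ unless $F_\alpha=F$. Here we have shrunk $X$ so that distinct weights have distinct germs at $x$. Hence the restriction of $c$ to $\Theta_x$ is $1+\omega(x)$. The Lang torsor over $\Theta_x$ is therefore induced from the torsor under the central subgroup $1+\sT$ given by the Artin--Schreier equation $\varphi(v)-v=\omega(x)$. Its monodromy group $Q_1$ is contained in $Q\cap(1+\sT)=Q_0$. A linear form $\lambda$ vanishes on $Q_1-1$ if and only if the linear function $\lambda(\omega)(x)$ on $\Theta_x$ is zero. The hypothesis gives $Q_1=Q_0$.

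\section{Towers of stable curves}\label{towers}

\subsection{}
Let $G$ be a finite group. A {\em $G$-variety} is a normal projective variety with an action of $G$, which need not be faithful. A {\em Galois alteration} $(S',G')\to(S,G)$ consists of a surjection $G'\to G$ and an equivariant alteration $S'\to S$, such that the kernel $N$ acts faithfully on $S'$ and $k(S')^N$ is purely inseparable over $k(S)$. Galois alterations are stable under composition.

A {\em marked curve} over a $G$-variety $S$ is an equivariant flat projective morphism $C\to S$, with connected nodal fibers and smooth generic fiber, together with a $G$-stable finite set of disjoint sections of its smooth locus. Then $C$ is a $G$-variety. The nodes and the marked points of a fiber are called {\em special}.

\subsection{}\label{ssred}
We use semi-stable reduction in the following form (\cite{dJ2} 2.4, \cite{Te1} 1.5; equivariance follows from the uniqueness of the stable modification over a normal base). Let $C\to S$ be an equivariant projective morphism from an integral scheme to a $G$-variety. Assume that its generic fiber is a smooth geometrically connected curve, and let $\Delta$ be a finite $G$-stable set of closed points of this curve. Then there exist a Galois alteration $(S',G')\to(S,G)$, a marked curve $C'\to S'$ and an equivariant $S'$-morphism $C'\to C\times_SS'$ such that:
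\begin{itemize}
\item[(a)] it is an isomorphism on the generic fibers, and the marks are the points above $\Delta$;
\item[(b)] every smooth rational component of a fiber that it contracts has at least three special points.
\end{itemize}
If $C$ is already a marked curve, we always include its marks in $\Delta$. The fibers of $C'\to C\times_SS'$ are then points or trees of smooth rational curves.

In this case, let $f$ be a non-zero section of a line bundle on $C$. By {\em marking $f$} we mean including in $\Delta$ the orbits of the zeros of $f$ on the generic fiber. If $c$ is an isolated zero of $f$ on a fiber $C_s$, the zero scheme of $f$ is flat over $S$ at $c$. So, for every $s'\in S'$ above $s$, some mark of $C'_{s'}$ coming from a zero of $f$ is mapped to $c$.

\begin{defi}\label{prepared}
A marked curve $C\to S$ is {\em prepared} if its fibers are stable pointed curves and if, for every $s\in S$ and every $\sigma\in G$ fixing $s$, the following conditions hold.
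\begin{itemize}
\item[(P1)] The element $\sigma$ does not exchange the two branches at any node of $C_s$.
\item[(P2)] If $\sigma$ has $p$-power order and fixes a non-special point of $C_s$, it is the identity on the component through this point.
\end{itemize}
\end{defi}

These conditions are preserved under pull-back by a Galois alteration.

\begin{lem}\label{prep}
In {\rm \ref{ssred}}, one can take $C'$ to be prepared, if one allows more marks and gives up {\rm (b)}.
\end{lem}

We may assume that $C$ is a marked curve. We apply \ref{ssred} twice.

(A) We first obtain (P1). At a node $c$, the curve has a formal equation $xx'=\pi$ over the base, and the ideal of the singular scheme of $C/S$ is $(x,x')$. A twist of this ideal by an ample line bundle is globally generated. So it has a section of the form $f=ax+a'x'$ at $c$, with $a$ and $a'$ units. This is an open condition on $c$ in the singular scheme. Hence finitely many sections suffice for all the nodes, and we mark them.

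Let $\sigma\in G'$ fix a point $s'$ and a node of $C'_{s'}$, whose image in $C_s$ we call $c$. Consider the tree whose vertices are the branches of $C_s$ at $c$ and the components contracted to $c$. It is enough to show that $\sigma$ fixes a vertex, for it then reverses no edge. This is clear if $c$ is smooth. Suppose that $c$ is a node, and take $f$ as above. Pull back to a trait which dominates $S'$ and is centered at $s'$, with valuation $v$. The points specializing to $c$ form an annulus. The components of the chain joining the two branches correspond to distinct values of $v(x)$. A mark in this annulus lies on the component given by its value of $v(x)$, or on a tree attached to this component. The zeros of $f$ in the annulus satisfy $v(x)=v(\pi)/2$. So do the zeros of its transform by $\sigma$, which has the same form. Hence the chain has a component with this value, and $\sigma$ preserves it.

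(B) Assume now that $C$ satisfies (P1). For each $\sigma\in G$, we mark non-zero sections generating a twist of the ideal of the fixed scheme $C^\sigma$. We also mark finitely many sections of a very ample line bundle, chosen so that every component of every fiber has three smooth points which are isolated zeros of one of them. A general section of high degree achieves this near any given point of $S$, so finitely many suffice. With \ref{ssred}(b), it follows that $C'$ is stable. It satisfies (P1), since an element fixing a point of $C_s$ fixes the branches at this point.

Let $\sigma\in G'$ have $p$-power order and fix a non-special point $c'$ on a component $\Gamma$ of $C'_{s'}$. Let $c$ be the image of $c'$ in $C_s$. Suppose that $\Gamma$ is contracted. Then $\sigma$ also fixes the node of $\Gamma$ that leads to a chosen branch at $c$. An automorphism of $\mP^1$ of $p$-power order with two fixed points is trivial. Suppose that $\Gamma$ is not contracted. Then $c$ is smooth and $c'$ is its only inverse image, so no mark is mapped to $c$. If $\sigma$ were not the identity on the component through $c$, then $c$ would be an isolated zero of one of the marked sections, which is impossible. This proves (P2).

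\subsection{}
A {\em $G$-tower} is a sequence of prepared curves
\[
Y_d\to Y_{d-1}\to\dots\to Y_0=\Spec(k)
\]
such that $Y_i$ is smooth over $W_{i-1}$. Here $W_0=Y_0$, and $W_i$ is the complement of the marks in the inverse image of $W_{i-1}$.

\begin{prop}\label{tower}
Let $S$ be a $G$-variety of dimension $d$ and $S^\circ$ a $G$-stable dense open subscheme. There exist a $G'$-tower $(Y_i)$ and a Galois alteration $(Y_d,G')\to(S,G)$ such that $W_d$ is mapped quasi-finitely into $S^\circ$ and that the kernel of $G'\to G$ acts freely on $W_d$.
\end{prop}

We follow de Jong's induction; the case $d=0$ is trivial. Let $K_1$ be the algebraic closure in $k(S)$ of a subfield of $k(S)^G$ of transcendence degree $d-1$ over $k$. For a large power $q$ of $p$, the compositum $k(S)K_1^{1/q}$ is the function field of a smooth projective geometrically connected curve over $K_1^{1/q}$. Choose an equivariant projective model $C\to S_1$ of this curve which dominates $S$. Let $\Delta$ be the set of points of its generic fiber which are not mapped into $S^\circ$, or at which $C\to S$ is not quasi-finite.

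By \ref{prep}, we get a Galois alteration $(S_1',G_1)\to(S_1,G)$ and a prepared curve $C'\to S'_1$. Choose a $G_1$-stable dense open subscheme of $S'_1$ on which the kernel of $G_1\to G$ acts freely, and above which $C'$ is smooth and the complement of the marks is mapped quasi-finitely into $S^\circ$. We apply the induction hypothesis to this open subscheme, and put $Y_d=C'\times_{S'_1}Y_{d-1}$.

\subsection{}\label{towerlog}
Let $(Y_i)$ be a $G$-tower. At a node, $Y_i$ has an equation $xx'=\pi$, where $\pi$ is invertible on $W_{i-1}$ and is thus a monomial. It follows by induction that $(Y_i,Y_i-W_i)$ is a toroidal pair, log-smooth over the previous one.

Let $y\in Y_d$, with images $y_i\in Y_i$. We choose a monomial $T_i$ at $y_i$ as follows. At a node, it is $x$. At a marked point, it is an equation of the mark. At any other point, it is $1$ plus a relative parameter. Then $T_1,\dots,T_i$ are log coordinates at $y_i$. By (P1) and induction, an element of $G$ fixing $y_i$ multiplies every monomial at $y_i$ by a unit.

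\begin{lem}\label{strata}
If $\sigma\in G$ has $p$-power order, its fixed locus in each $Y_i$ is a union of strata.
\end{lem}

We argue by induction on $i$. Strata are connected, so it suffices to show that the fixed locus is open in each of them. Let $c\in Y_i$ be fixed, with image $s$ in a stratum $\Sigma$ of $Y_{i-1}$. Then $\sigma$ acts trivially on $\Sigma$. The marks and the nodes above $\Sigma$ form an \'etale $\Sigma$-scheme, which settles the case where $c$ is special.

Otherwise, $\sigma$ is the identity on the component through $c$, by (P2). \'Etale locally on $\Sigma$, the normalization of $Y_i\times_{Y_{i-1}}\Sigma$ is a disjoint union of families of smooth stable pointed curves. Their automorphism schemes are unramified. So $\sigma$ is the identity on the family containing $c$, near $s$.

\section{Good actions}\label{goodsec}

\subsection{}\label{adm}
We call an action of $G$ on an snc-pair $(Y,E)$ {\em admissible} if it is free on $Y-E$ and if every component of $E$ is equal to or disjoint from each of its translates. The graph of $\sigma\in G$ then lifts to the blow-up $(Y\times Y)'$ of (\cite{AS} 1.3). The {\em logarithmic fixed scheme} of $\sigma$ is the inverse image in $Y$ of the framed diagonal. It is contained in the fixed locus, and its ideal at a fixed point is $I_\sigma$.

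Let $G_y$ be the stabilizer of a point $y$, and let $t_1,\dots,t_r$ be equations of the components of $E$ through $y$. The elements whose logarithmic fixed scheme contains $y$ form the kernel $P_y$ of the homomorphism
\begin{equation}\label{adma}
G_y\to(k^\times)^r,\qquad\sigma\mapsto\big((\sigma^*t_i/t_i)(y)\big)_i.
\end{equation}
It is a $p$-group, and hence the unique $p$-Sylow subgroup of $G_y$. Indeed, let $\tau\in P_y$ have order prime to $p$. By averaging, we can make the $t_i$ invariant under $\tau$ and complete them to a system of parameters made of eigenvectors. The fixed locus of $\tau$ then meets $Y-E$, so $\tau=1$.

\begin{defi}\label{gooddef}
An admissible action is {\em good} if the following conditions hold.
\begin{itemize}
\item[(i)] The logarithmic fixed scheme of each $\sigma\neq1$ is an effective boundary divisor $D_\sigma$, possibly zero.
\item[(ii)] Any two sums of at most $|G|$ divisors $D_\sigma$, with repetitions allowed, are comparable near each point.
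\end{itemize}
\end{defi}

\subsection{}\label{toric}
Let $G$ act on a projective toroidal pair, freely outside the boundary, and let finitely many non-zero monomial ideals be given. There is an equivariant projective logarithmic blow-up which is an snc-pair with an admissible action, and on which these ideals become invertible. It is obtained by blowing up the translates of the ideals, applying the canonical toric resolution (\cite{Ni} \S5, \cite{IT} \S3) and passing to the barycentric subdivision (\cite{dJ1} 7.2). It is log-\'etale and does not change the complement of the boundary. Applied to ideals $\co(-F)+\co(-F')$, it makes any finite set of effective boundary divisors totally ordered near each point.

\subsection{}\label{proofgood}
We prove Theorem \ref{good}. We apply \ref{tower} to the normalization of $X$ in $V$ and to its open subscheme $V$. We get a group $G$ and a $G$-tower $(Y_i)$. The group $G$ acts freely on $W_d$, the morphism $W_d\to V$ is quasi-finite, and $k(Y_d)^G$ is purely inseparable over $k(X)$.

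For $\sigma\neq1$ of $p$-power order, let $\fa_{\sigma,i}$ be the ideal of the reduced fixed locus of $\sigma$ in $Y_i$. It is zero or monomial by \ref{strata}, and $\fa_{\sigma,0}=0$. Choose $N\geq1$ such that $\fa_{\sigma,i}^N$ is contained in the ideal of the fixed scheme, for all $\sigma$ and $i$. Then choose a power $q$ of $p$ with $q\geq N(N+1)$, and put $q_i=q^{d-i}$.

For a normal variety $S$, we denote by $S^{1/q}$ its normalization in $k(S)^{1/q}$. We define
\[
Y'_0=Y_0,\qquad Y'_i=Y_i\times_{Y_{i-1}}(Y'_{i-1})^{1/q}.
\]
Each $Y'_i$ is a marked curve over $(Y'_{i-1})^{1/q}$, which is isomorphic to $Y'_{i-1}$ up to an automorphism of $k$. So $Y'_d$ is toroidal. It is finite and radicial over $Y_d$, the group $G$ acts on it, and the $T_i^{1/q_i}$ are log coordinates on it.

We apply \ref{toric} twice to $Y'_d$. The first time, we make invertible the pull-backs of the non-zero ideals among the $\fa_{\sigma,i}$ and the $\fa_{\sigma,i}^{N+1}+\fa_{\sigma,i-1}$. Let $\mathcal D$ be the finite set of effective boundary divisors on this first blow-up which are bounded by the divisor of some non-zero $\fa_{\sigma,i}^N$. The second time, we make $\mathcal D$ totally ordered near each point. Let $(Y,E)$ be the result. We claim that it satisfies \ref{gooddef}(i).

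By \ref{adm}, it suffices to consider an element $\sigma\neq1$ of $p$-power order and a point $y\in Y$ that it fixes. Put
\[
\delta_i=\sigma^*T_i/T_i-1,\qquad\varepsilon_i=\delta_i^{1/q_i}.
\]
Let $m_i$ be a local generator of $\fa_{\sigma,i}$ on the first blow-up. It is zero or a monomial, and it vanishes at $y$. Lemma \ref{coords}, applied to $Y$ and to $Y_i$, gives
\begin{equation}\label{proofgooda}
I_\sigma=(\varepsilon_1,\dots,\varepsilon_d),\qquad (m_i^N)\subset(\delta_1,\dots,\delta_i)\subset(m_i).
\end{equation}
For each $i\geq1$, we are in one of the following cases.
\begin{itemize}
\item[(a)] $m_i=0$. Then $\varepsilon_i=0$.
\item[(b)] $m_i\neq0$ and $m_i^{N+1}$ divides $m_{i-1}$. By \eqref{proofgooda}, we have $m_i^N\in(\delta_i,m_i^{N+1})$, so $\delta_i$ divides $m_i^N$. Hence $\varepsilon_i$ is a monomial on the first blow-up, and its divisor is the germ of an element of $\mathcal D$.
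\item[(c)] $m_{i-1}\neq 0$ and $m_{i-1}$ divides $m_i^{N+1}$. By \eqref{proofgooda}, we have $\delta_i^{N(N+1)}\in(\delta_1,\dots,\delta_{i-1})$.
\end{itemize}
Let $\varepsilon$ be an $\varepsilon_i$ of type (b) which divides all the others of this type at $y$; we put $\varepsilon=0$ if there is none. We show by induction on $i$ that $\varepsilon$ divides $\varepsilon_i$. Only case (c) needs an argument. For $j<i$, the element $\delta_j=\varepsilon_j^{q_j}$ is divisible by $\varepsilon^{qq_i}$. Hence
\[
\varepsilon_i^{N(N+1)q_i}\in(\varepsilon^{qq_i})\subset(\varepsilon^{N(N+1)q_i}),
\]
and $\varepsilon$ divides $\varepsilon_i$ by normality. So $I_\sigma=(\varepsilon)$. Since $\sigma\neq1$, the element $\varepsilon$ is not zero and is therefore a monomial. This proves the claim.

Condition \ref{gooddef}(i) is preserved by a further equivariant logarithmic blow-up, and $D_\sigma$ is replaced by its pull-back. Indeed, the charts of the blow-up are generated by ratios of monomials, which $\sigma$ multiplies by elements of $1+I_\sigma$. A last application of \ref{toric} therefore gives \ref{gooddef}(ii).

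Let $X'$ be the topological space $Y/G$ with the sheaf $\co_{Y/G}\cap k(X)$. It is a normal projective variety, and we have morphisms
\begin{equation}\label{Xprime}
Y/G\to X'\to X.
\end{equation}
The first is a finite universal homeomorphism and the second is birational. The image $U'$ of $W=Y-E$ in $X'$ is quasi-finite and birational over $U$. By Zariski's main theorem, it is an open subscheme of $U$. This completes the proof.

\subsection{}
We prove Theorem \ref{RR}. As $W/G\to U'$ is a universal homeomorphism, we have (\cite{Il} \S2)
\[
\chi_c(U',\cF)=\frac1{|G|}\sum_\sigma\beta(\sigma)\,\Tr\big(\sigma,H^*_c(W,\mQ_\ell)\big),
\]
where $\sigma$ runs over the elements of order prime to $\ell$. For $\sigma=1$, the trace is $\int_Yc(T_Y(-\log E))$.

Let $\sigma\neq1$. Its lifted graph meets the strict transforms of $E\times Y$ and of $Y\times E$ in the same set, namely the union of the components of $E$ moved by $\sigma$. By (\cite{KS} 2.3.4), the trace of $\sigma$ is then the intersection number of this graph with the framed diagonal in $(Y\times Y)'$. The normal bundle of the framed diagonal is $T_Y(-\log E)$, and the intersection is the Cartier divisor $D_\sigma$ of the graph. So the intersection number is $\int_Yc(T_Y(-\log E))\,D_\sigma/(1+D_\sigma)$ (\cite{Fu} 6.1). Finally, $D_\sigma=0$ unless $\sigma$ has $p$-power order (\ref{adm}).

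\section{Removal of the inseparable extension}\label{insep}

\subsection{}\label{pres}
We keep the notation of \ref{proofgood}. Put $K=k(X)$ and $K'=k(Y)^G$, and let $L$ be the separable closure of $K$ in $k(Y)$. Then $L/K$ is Galois of group $G$, and $k(Y)=L\otimes_KK'$.

Let $K_1$ be a field between $K$ and $K'$. A {\em presentation} of $K_1$ consists of the following data.
\begin{itemize}
\item[(a)] A product $\bH_1$ of general linear groups, and a $G$-equivariant $\bH_1$-torsor $\mT_1\to Y$ with a $G$-invariant generic trivialization.
\item[(b)] A connected quasi-projective snc-pair $(Y^1,E^1)$ with an action of $G\times\bH_1$, for which the action of $G$ is good, and an invariant morphism $Y^1\to X'$.
\item[(c)] An equivariant finite universal homeomorphism $\mT_1\to Y^1$ over $X'$ which matches the boundaries and identifies $k(Y^1)$ with the subfield $LK_1(\bH_1)$ of $k(\mT_1)=LK'(\bH_1)$.
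\end{itemize}
The group $G\times\bH_1(k)$ then acts transitively on the fibers of $Y^1(k)\to X'(k)$.

\begin{prop}\label{descent}
The field $K$ has a presentation.
\end{prop}

The pair $(Y,E)$, with the trivial group, is a presentation of $K'$. So it is enough to pass from a presentation of $K_1$ to one of $K_2$, when $K_1=K_2(\theta)$ has degree $p$ over $K_2$. Let $\partial$ be the derivation of $k(Y^1)$ with kernel $LK_2(\bH_1)$ such that $\partial\theta=1$. It commutes with $G\times\bH_1$, and $\partial^p=0$.

As a rational section of $T_{Y^1}(-\log E^1)$, the derivation $\partial$ has an invariant polar divisor, which therefore does not dominate $X'$. Choose an effective Cartier divisor $A$ on $X'$ whose pull-back is at least this polar divisor, at least $E^1$, and at least $2D_\sigma$ for all $\sigma\neq1$. Let $a\in K$ be a local equation of $A$. Then $\partial a=0$, and $a\partial$ is a regular logarithmic vector field.

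Let $\Phi\to Y^1$ be the frame bundle of $\co\oplus\co(-2A)$. We embed this bundle in $k(Y^1)^2$ as the lattice spanned by the columns $(1,\theta)$ and $(0,a^2)$. This gives a generic trivialization of $\Phi$, invariant under $G\times\bH_1$, with matrix coordinate
\[
\mathsf x=\begin{pmatrix}1&0\\ \theta&a^2\end{pmatrix}\gamma,
\]
where $\gamma=(\gamma_{ij})\in\GL_2$ is a regular local coordinate on the fibers of $\Phi$. We extend $\partial$ by $\partial\mathsf x=0$ and put $\xi=a^2\partial$. Then
\[
\xi\gamma_{1j}=0,\qquad \xi\gamma_{2j}=-\gamma_{1j},\qquad\xi^p=0.
\]
So $\xi$ is regular on $\Phi$. Near any point one of the $\gamma_{1j}$ is invertible, and $u=-\gamma_{2j}/\gamma_{1j}$ satisfies $\xi u=1$.

Let $Y^2$ be the topological space $\Phi$ with the kernel of $\partial$ in $\co_\Phi$ as structure sheaf. By Taylor's formula, $\co_\Phi$ is free over $\co_{Y^2}$ with basis $1,u,\dots,u^{p-1}$, and the operator
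\[
\Pi=\sum_{j<p}\frac{(-u)^j}{j!}\,\xi^j
\]
maps $\co_\Phi$ to $\co_{Y^2}$. In particular, $Y^2$ is smooth. It is quasi-projective, it maps to $X'$, and it carries an action of $G\times\bH_2$, where $\bH_2=\bH_1\times\GL_2$. Its function field is $LK_2(\bH_2)$. We put $\mT_2=\mT_1\times_{Y^1}\Phi$.

For a local function $m$ on $Y^1$ invertible outside $E^1$, we have
\begin{equation}\label{descenta}
\Pi m\in m(1+a\co_\Phi).
\end{equation}
As $a$ vanishes on the boundary, the components of the boundary have local equations in $\co_{Y^2}$. By flat descent of regularity, the image $E^2$ of the boundary has simple normal crossings. The action of $G$ is admissible, since $\Phi\to Y^2$ is a homeomorphism.

The logarithmic fixed scheme of $\sigma$ on $\Phi$ is the pull-back of $D_\sigma$, because $\gamma$ is $G$-invariant. So the ideal $I_\sigma$ of $Y^2$ generates an ideal of $\co_\Phi$ contained in $\co(-D_\sigma)$. If $\sigma^*m/m-1$ is an equation of $D_\sigma$, then so is $\sigma^*\Pi m/\Pi m-1$, by \eqref{descenta} and the choice of $A$. Thus the logarithmic fixed scheme of $\sigma$ on $Y^2$ is a boundary divisor whose pull-back to $\Phi$ is that of $D_\sigma$. Hence the action on $(Y^2,E^2)$ is good.

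\section{The ramification lattice}\label{lattice}

\subsection{}\label{fil}
In this section, $(Y,E)$ is any connected quasi-projective snc-pair with a good action of $G$. We fix a point $y$, write $P=P_y$ and identify divisors with their germs at $y$. For $\sigma\neq1$ in $P$ and any boundary divisor $F$, we have
\begin{equation}\label{fila}
(\sigma^*-1)\,\co(F)\subset\co(F-D_\sigma).
\end{equation}

We give the weight $D_{\sigma_1}+\dots+D_{\sigma_r}$ to the expression $(\sigma_1-1)\cdots(\sigma_r-1)\in\mF_p[P]$, where $r\geq0$ and $\sigma_i\in P-\{1\}$. The product vanishes if $r\geq|P|$. So the weights of the non-zero products form a finite set, which is totally ordered by \ref{gooddef}(ii). Let $\Fil^F$ (resp. $\Fil^{F+}$) be the span of the products of weight $\geq F$ (resp. $>F$). These are two-sided ideals, and $\Fil^{0+}$ is the augmentation ideal.

We choose a basis $b_0=1,b_1,\dots$ of $\mF_p[P]$ adapted to this filtration, and denote by $F_\alpha$ the weight of $b_\alpha$. Then $b_\alpha b_\beta$ is a combination of basis elements of weight $\geq F_\alpha+F_\beta$. We also put
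\[
P^F=P\cap(1+\Fil^F),\qquad P^{F+}=P\cap(1+\Fil^{F+}).
\]
These are normal subgroups of $P$. For $F>0$, the map $\sigma\mapsto\sigma-1$ induces an injective homomorphism
\begin{equation}\label{filb}
P^F/P^{F+}\to\Fil^F/\Fil^{F+}.
\end{equation}

\begin{lem}\label{exact}
An element $\sigma\neq1$ of $P$ belongs to $P^F$ if and only if $D_\sigma\geq F$.
\end{lem}

The condition is clearly sufficient. Conversely, by \eqref{fila}, the elements of $\Fil^F$ act on rational functions by operators which map each $\co(F')$ into $\co(F'-F)$. If $\sigma-1$ is one of them, then $\sigma^*m/m-1\in\co(-F)$ for every monomial $m$. Hence $D_\sigma\geq F$.

\subsection{}\label{bundle}
We define lattices in the group algebras $k(Y)[P]$ and $k(Y)[G]$, in which $k(Y)$ is central, by
\[
\cA_y=\sum_F\co(F)_y\otimes\Fil^F=\bigoplus_\alpha\co(F_\alpha)_y\,b_\alpha,\qquad
\cE_y=\bigoplus_{\rho\in P\backslash G}\cA_y\,\rho.
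\]
The $\cE_y$ are the stalks of a vector bundle $\cE$ of rank $n=|G|$ on $Y$, that we call the {\em ramification lattice}.

To see this, take a neighborhood of $y$ which meets only the components of $E$ through $y$. The group $P$ preserves these components. So, on this neighborhood, we have $D_{\tau\sigma\tau^{-1}}=D_\sigma$ for $\sigma,\tau\in P$. For a point $y'$ of the neighborhood, $P_{y'}$ is therefore a normal subgroup of $P$. In a product $\prod(\sigma_i-1)$, the factors with $\sigma_i\notin P_{y'}$ have weight zero at $y'$. We can expand these factors and move the $\sigma_i$ to the right, without changing the weights of the other factors. So the generators of $\cA_y$ generate $\cA_{y'}\cdot\mF_p[P]$ at $y'$, and those of $\cE_y$ generate $\cE_{y'}$.

We let $G$ act on the total space $(Y-E)\times k[G]$ of $\cE|(Y-E)$ by $\sigma(y,v)=(\sigma y,\sigma v)$. Since $\sigma(D_\tau)=D_{\sigma\tau\sigma^{-1}}$, this action extends to the total space of $\cE$. Let $\tZ\to Y$ be the frame bundle of $\cE$, with the pull-back of $E$ as boundary. Its tautological sections $e_1,\dots,e_n\in k(\tZ)[G]$ satisfy
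\begin{equation}\label{bundlea}
\sigma^*e_i=\sigma e_i\qquad(\sigma\in G).
\end{equation}

\begin{lem}\label{frames}
Let $z$ be a point of $\tZ$ above $y$, $B$ the henselization of its local ring and $\fm$ the maximal ideal of $B$.

{\rm (i)} The stabilizer of $z$ in $G$ is $P$, and \eqref{fila} holds with $B$ in place of $\co$.

{\rm (ii)} There is an element $h=1+\sum_{\alpha\geq1}h_\alpha b_\alpha$ such that $h_\alpha\in\fm(F_\alpha)$ and $\sigma^*h=\sigma h$ for all $\sigma\in P$.
\end{lem}

(i) An element of $G_y-P$ permutes the summands $\cA_y\rho$ non-trivially, so it fixes no frame of the fiber of $\cE$ at $y$. Let $\sigma\in P-\{1\}$. The coefficients of the $b_\alpha\rho$ in the $e_i$, multiplied by equations of the $F_\alpha$, are relative coordinates on $\tZ$. By construction, $(\sigma-1)\cE_y\subset\cE_y(-D_\sigma)$. By \eqref{bundlea} and \eqref{fila}, these coordinates are therefore fixed by $\sigma$ modulo $\co(-D_\sigma)$. The assertion follows.

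(ii) Some $k$-linear combination of the $e_i$ has the value $1$ at $z$ in the fiber of $\cE$. Project it to the summand $\cA_y$; this projection commutes with left multiplication by $P$. The augmentation of the result is a $P$-invariant unit of $B$. Dividing by it, we obtain $h$.

\begin{prop}\label{quot}
Let $P^{F+}\subset N\subset N'\subset P^F$ be subgroups with $[N':N]=p$. Let $\lambda$ be a linear form on $\mF_p[P]$ which vanishes on the $b_\alpha$ of weight different from $F$ and on $N-1$, but not on $N'-1$. Put $w=\lambda(h)$.

{\rm (i)} The components of the boundary through $z$ have equations $t_1,\dots,t_r$ in $B^{N'}$. This ring is regular, and the $t_i$ are part of a regular system of parameters.

{\rm (ii)} Let $m\in B^{N'}$ be an equation of $F$, and put $v=mw$ and $s=m^p(w^p-w)$. Then $s\in B^{N'}$ and
\[
B^N=B^{N'}[v]/(v^p-m^{p-1}v-s).
\]

{\rm (iii)} The form $ds$ is not zero in $\Omega^1_{B^{N'}}(\log t_1\cdots t_r)\otimes k$.
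\end{prop}

A form $\lambda$ exists for any pair $N\subset N'$, by \eqref{filb}. We argue by induction on the order of $N'$. So we may assume that $B^N$ is regular and that the boundary is defined by a part of a regular system of parameters of $B^N$.

For $\tau\in P^F$ and $\alpha\geq1$, we have $(\tau-1)b_\alpha\in\Fil^{F+}$. Hence $\tau^*w-w=\lambda(\tau-1)$. So $w$ is $N$-invariant, and $\sigma^*w=w+1$ for some $\sigma\in N'$. Every element $f$ of $\Frac(B^N)$ is thus a polynomial in $w$ of degree $<p$ over $\Frac(B^{N'})$, on which $\nabla=\sigma^*-1$ acts as the difference operator. Let $\Pi f$ be its constant term. Newton's interpolation formula gives
\begin{equation}\label{quota}
\Pi f=\sum_{j<p}\binom{-w}{j}\nabla^jf,\qquad f=\sum_{j<p}\Pi(\nabla^jf)\binom wj.
\end{equation}

By \ref{exact}, we have $D_\sigma\geq F$. So $\nabla$ maps $B(F')$ into $B(F'-F)$ for every boundary divisor $F'$. By \ref{frames}(ii), we have $\binom{-w}j\in\fm(jF)$ for $j\geq1$. The first formula in \eqref{quota} then shows that $\Pi f-f\in\fm(F')$ for every $N$-invariant $f\in B(F')$. In particular, $\Pi$ transforms equations in $B^N$ of the boundary components into equations in $B^{N'}$.

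Let $f\in B^N$. Then $\Pi(\nabla^jf)\in m^jB^{N'}$ and $m^j\binom wj\in B^{N'}[v]$. As $v\in B^N$, the second formula in \eqref{quota} proves (ii). So $B^N$ is free over $B^{N'}$, and (i) follows by flat descent of regularity.

Finally, $v$ and $s$ lie in $\fm$, and $m\in(t_1,\dots,t_r)$. The local ring
\[
B^N/(t_1,\dots,t_r)=\big(B^{N'}/(t_1,\dots,t_r)\big)[v]/(v^p-s)
\]
is regular. So $s$ is a regular parameter of $B^{N'}/(t_1,\dots,t_r)$, which proves (iii).

\begin{teo}\label{cleanZ}
The quotient $Z=\tZ/G$, with the image $D_Z$ of the boundary, is an snc-pair. Every locally constant constructible sheaf of $\Lambda$-modules on $Z-D_Z$ trivialized by $\tZ$ is clean along $D_Z$. Near the image of $z$, the non-zero conductors of its isoclinic summands pull back to divisors $pD_\sigma$, with $\sigma\in P$.
\end{teo}

The henselian local ring of $Z$ at the image $x$ of $z$ is $B^P$. So the first assertion follows from \ref{quot}(i) and from admissibility.

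On an \'etale neighborhood of $x$, the covering $\tZ\to Z$ is induced from a $P$-covering on which $h$ is defined. The sheaf is associated to a finite $\Lambda[P]$-module $M$. As $p$ is invertible in $\Lambda$, we have
\[
M=M^P\oplus\bigoplus_{F>0}M_F,
\]
where $P^{F+}$ acts trivially on $M_F$ and $P^F$ has no non-zero invariant in $M_F$. The first summand is constant, hence clean. If $M_F\neq0$, then $P^F\neq P^{F+}$, and $F$ is one of the $D_\sigma$ by \ref{exact}.

For such an $F$, we apply \ref{lang} to
\[
\sA=\mF_p[P]/\Fil^{F+},\qquad \sT=\Fil^F/\Fil^{F+},\qquad Q=P/P^{F+},\qquad Q_0=P^F/P^{F+}
\]
and to the image of $h$, which is $P^{F+}$-invariant. By \ref{crit} and \ref{langcrit}, it remains to show that $\lambda(\omega)$ does not vanish at $x$ when $\lambda$ is not zero on $Q_0-1$.

Let $N'=P^F$, and let $N$ be the kernel of $\tau\mapsto\lambda(\tau-1)$ on $N'$. It suffices to prove that the pull-back of $\lambda(\omega)$ to $B^{N'}$ does not vanish at the closed point, as a section of $\Omega^1(\log)(pF)$. With the notation of \ref{quot}, formula \eqref{langb} gives
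\[
\lambda(\omega)=-dw-\lambda\big((h^{-1}-1)\,dh\big)=\frac{ds}{m^p}-\lambda\big((h^{-1}-1)\,dh\big).
\]
The last term is a combination of products $h_{\alpha_1}\cdots h_{\alpha_{j-1}}dh_{\alpha_j}$ with $j\geq2$, $\alpha_i\geq 1$ and $\sum F_{\alpha_i}\leq F$. Each factor has weight $<F$. The $h_\alpha$ of weight $<F$ are $N'$-invariant, because $(\tau-1)h$ has its terms in $\Fil^F$ for $\tau\in P^F$. So the last term belongs to $\Omega^1_{B^{N'}}(\log)(F)$. Its image in the fiber of $\Omega^1_{B^{N'}}(\log)(pF)$ is zero. The image of $ds/m^p$ is not zero, by \ref{quot}(iii). This completes the proof.

\section{Clean models}\label{end}

\subsection{}
We prove Theorem \ref{main}. Let $G$, $(Y,E)$ and $X'$ be as in \ref{proofgood}, and let $(\bH_1,\mT_1,Y^1)$ be a presentation of $K=k(X)$ (\ref{descent}). We apply \S\ref{lattice} to $(Y^1,E^1)$. The connected group $\bH_1$ commutes with $G$ and preserves each boundary component, so the ramification lattice is $\bH_1$-equivariant. Hence $\bH=\bH_1\times\GL_n$ acts on $\tZ$ and on $Z=\tZ/G$. We put $\cX=[Z/\bH]$. It is a smooth stack over $X'$, and $Z-D_Z$ is mapped to $U'$. Since $k(V)\subset L\subset k(\tZ)$, assertion (iii) follows from \ref{cleanZ}.

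The scheme $\mT_1\times_{Y^1}\tZ$ is an $\bH$-torsor over $Y$, and it is finite and surjective over $Z$. It therefore defines a finite surjective morphism $Y\to\cX$. The diagonal of $\cX$ is affine. Its base change $Y\times_\cX Y\to Y\times Y$ has a projective source and is therefore finite. So the diagonal is finite, and $\cX$ is proper.

The group $\bH(k)$ acts freely on $\tZ(k)$, with quotient $Y(k)$. Hence $\cX\to X'$ is bijective on points. By \ref{frames}(i), the group of $k$-points of the stabilizer at the image of $y\in Y$ is $G_y/P_y$. It is abelian of order prime to $p$, by \eqref{adma}. The stabilizer is a finite group scheme, so its neutral component is infinitesimal. This proves (i). The two inertia groups in (ii) are the images of $P_y$ and of $G_y$ in the Galois group of $V/U$, which proves (ii).

It remains to see that $\cX\to X'$ is birational. We have $k(\tZ)=L(\bH)$. The group $G$ acts on it through its action on $L$ and through the regular representation on the factor $\GL_n$. By Hilbert's theorem 90, we can change the generic trivialization of $\cE$ so that $G$ acts on $L$ only. Then $k(Z)=K(\bH)$, compatibly with the action of $\bH$. The resulting birational map from $Z$ to $X'\times\bH$ is an isomorphism between $\bH$-stable dense open subschemes. As $\bH(k)$ is transitive on the fibers over $X'$, these are the inverse images of a dense open subscheme of $X'$. Over it, $\cX\to X'$ is an isomorphism.

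\begin{rema}\label{necessity}
We explain why the same statement with a scheme in place of $\cX$ would give a smooth proper model of every variety. It suffices to treat an irreducible affine hypersurface $g=0$ in $\mathbb A^n$. Let $f=g/t$, and consider the sheaf $\cL_\psi(f)$ on $\mathbb A^n\times(\mP^1-\{t=0\})$. Suppose that it is clean, of conductor $R$, on an snc-pair which is proper and birational over $\mP^n\times\mP^1$. Let $T$ be the strict transform of $t=0$.

Along $T$, the Fourier dual support is, up to sign, the closure of the generic value of $df$. It is finite over $T$ and misses the zero section. So $df$ defines a nowhere vanishing section of $\Omega^1(\log)(R)|T$. Write locally $f=g_1/m$, where $m$ is an equation of $R$. The residue of $m\,df$ along $T$ is $-g_1|T$. Hence $g_1|T$ is regular, and its differential does not vanish at its zeros. The strict transform in $T$ of the hypersurface $g=0$ is a component either of the zero divisor of $g_1|T$ or of the boundary of $T$. In both cases it is smooth and proper.
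\end{rema}

\end{document}
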